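# Lacunary modular forms of half-integral weight are theta series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic modular form of half-integral weight on $\Gamma_0(N)$, with any character, is lacunary only if it is a linear combination of unary theta series. In particular $\eta^r$ is not lacunary for any odd $r\ge5$, which completes Serre's classification of the lacunary powers of $\eta$. It also follows that, for every newform of even weight and trivial character, the quadratic twists with nonzero central value have positive upper density.

## 1. Introduction

For $g=\sum a(n)q^n$ put $\mathcal N_g(X)=\#\{n\le X: a(n)\ne0\}$. The series is *lacunary* if $\mathcal N_g(X)=o(X)$.

Serre [Se81] proved that a form of integral weight at least 2 is lacunary exactly when it is a combination of CM forms. He deduced that, for even $r>0$, the power $\eta^r$ of Dedekind's function is lacunary exactly when $r\in\{2,4,6,8,10,14,26\}$ [Se85]. The identities of Euler and Jacobi show that $\eta$ and $\eta^3$ are lacunary. The case of odd $r\ge5$, and of half-integral weight in general, has remained open. See [HNW] for computations.

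**Previous results.** A *unary theta series* is a series $\sum_{n\in\mathbb Z}\chi(n)n^jq^{mn^2}$ with $j\in\{0,1\}$. For other cusp forms of half-integral weight, and for the corresponding quadratic twists, the best results I know are these.

- Ono and Skinner [OS] proved the lower bound $X/\log X$ for eigenforms. Ono [On98] proved Gordon's conjecture that $\mathcal N_g(X)=O(X^{1-\varepsilon})$ only for combinations of unary theta series.
- Ono [On01] and Kriz and Nordentoft [KN] obtained $X/(\log X)^{1-\delta}$ when enough Hecke eigenvalues are 2-adic units.
- Positive density was known for special forms. Congruences modulo 3 give some examples (James [Ja], Kohnen [Ko], Vatsal [Va]). For elliptic curves over $\mathbb Q$ it follows from Smith's theorem [Sm] and the 2-converse. That converse was announced by OpenAI, and Burungale and Tian [BT] give a self-contained proof for curves with abelian two-division field.

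**New results.**

**Theorem 1.** *Let $k\ge1$, $4\mid N$, and let $g=\sum a(n)q^n\in S_{k+1/2}(N,\psi)$ not be a linear combination of unary theta series. Then, for all large $X$,*
$$\sum_{2\le n\le X,\ a(n)\ne0}\frac1{n\log n}\gg_g\log\log X .$$
*In particular $\limsup\mathcal N_g(X)/X>0$. Also $\mathcal N_g(X)\gg_g X/(\log X)^{1-\delta_g}$ for some $\delta_g>0$ and all large $X$.*

**Corollary 2.** *A holomorphic modular form of half-integral weight on $\Gamma_0(N)$, with any character, is lacunary if and only if it is a linear combination of unary theta series.*

**Corollary 3.** *For an integer $r\ge1$, the series $\prod_{n\ge1}(1-q^n)^r$ is lacunary if and only if $r\in\{1,2,3,4,6,8,10,14,26\}$.*

**Corollary 4.** *Let $f$ be any newform of weight $2k$ and trivial character. The fundamental discriminants $D$ with $L(f\otimes\chi_D,k)\ne0$ have positive upper density.*

I do not prove that the lower natural density is positive.

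**Method.** The starting point is the technique of [BT, §§5–7], which follows OpenAI's manuscripts and builds on [OS]. One adjoins a twisting prime by an operator $\mathsf U_p-u\mathsf V_p$, divides down to the minimal 2-adic valuation, and multiplies by $\theta\equiv1\pmod 2$. The coefficients can then be read through Galois traces and an inertia identity.

In [BT] the minimum comes from a sharp bound, proved with Beilinson–Kato elements. No such bound is available here. Instead we adjoin the prime factors of a random integer one at a time, and take a new minimum $\nu$ after each step. The resulting form modulo 2 has a nilpotency index, its *depth*.

If the depth is bounded, many coefficients are nonzero (§7). If it is large, almost every prime that raises $\nu$ acts like a reflection in a dihedral group (§5). Such primes raise $\nu$ slowly (§6), more slowly than Waldspurger's formula allows (§4). So the depth is bounded a positive proportion of the time (§8).

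No theorem of [BT] or of OpenAI is used.

## 2. Quoted results and a reduction

Write $G[n]$ for the $n$th coefficient of $G$, with $G[n]=0$ for $n\notin\mathbb Z$. Put $\theta=\sum_{n\in\mathbb Z}q^{n^2}$. Let $\chi_m$ be the character of $\mathbb Q(\sqrt m)$, and put $\psi_0=\psi\chi_{-4}^k$.

**(Q1)** [Sh] On $S_{k+1/2}(N,\psi)$ the operators $T(p^2)$, $p\nmid N$, are simultaneously diagonalizable, and
$$(T(p^2)G)[n]=G[p^2n]+\psi_0(p)\big(\tfrac np\big)p^{k-1}G[n]+\psi_0(p)^2p^{2k-1}G[n/p^2].$$
The operators $(\mathsf U_mG)[n]=G[mn]$ and $(\mathsf V_mG)[n]=G[n/m]$ map this space to $S_{k+1/2}(Nm,\psi\chi_m)$. Twisting by a real character modulo $m$ preserves $\psi$ and raises the level only at primes dividing $m$. These operations preserve the eigenvalues at primes outside the new level. The space has a basis with coefficients in a number field and bounded denominators (see also [SS]).

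**(Q2)** [Sh], [Wa, Théorème 1 and Corollaire 2] Let $g=\sum a(n)q^n$ be orthogonal to the unary theta series, with $T(p^2)g=\lambda_pg\neq 0$ or $T(p^2)g=0=\lambda_p$ for each $p\nmid N$, and $g\ne0$. There is a cuspidal newform $f=\sum b_nq^n$ of weight $2k$ and trivial character, unramified outside $N$, with $\lambda_p=\psi_0(p)b_p$. If $a(1)=1$, then $L(f,k)\ne0$ and
$$a(n)^2=\psi(n)\,n^{k-1/2}\,L(f\otimes\chi_n,k)/L(f,k)$$
for squarefree $n$ that are unit squares in $\mathbb Q_p$ for all $p\mid N$. Every newform of even weight and trivial character has a quadratic twist that arises in this way [OS, §2].

(The hypothesis at 2 in Théorème 1 is met after twisting $g$ by a character of large 2-power conductor. This changes neither $f$ nor $a(1)$.)

**(Q3)** [De], [Ca] A newform $F$ of weight $w\ge2$, level $M$ and character $\varepsilon$ has a 2-adic representation $\rho_F$, unramified outside $2M$. At $\mathrm{Fr}_\ell$ it has trace $F[\ell]$ and determinant $\varepsilon(\ell)\ell^{w-1}$, and $|F[\ell]|\le2\ell^{(w-1)/2}$. Suppose an odd prime $p$ divides both $M$ and the conductor of $\varepsilon$ exactly once. Then $\rho_F$ is locally at $p$ a sum of two characters, one of them unramified with Frobenius value $F[p]$.

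**(Q4)** [DR, VII, Corollaire 3.12] Let $v$ be a valuation above 2, and put $v(F)=\min_n v(F[n])$. If $F$ has integral weight on $\Gamma(M)$ and algebraic coefficients, $2^j\,\|\,M$ and $\gamma\in\Gamma_0(2^j)$, then $v(F|\gamma)=v(F)$. Since $v(\theta F)=v(F)$, this also holds in half-integral weight, with the theta multiplier.

**(Q5)** Call a finite group *$B$-almost abelian* if it has normal subgroups $K\le U$ with $U/K$ abelian, $|K|\le B$, and $U$ of index at most $B$. If a proportion at least $\beta$ of the elements of a finite group satisfy $x^2=1$, then the group is $B(\beta)$-almost abelian. Indeed, the Frobenius–Schur formula and Cauchy–Schwarz show that two elements commute with probability at least $\beta^2$, and Neumann's theorem [Ne] then gives the conclusion (cf. [Ma]).

**(Q6)** [LS, Definition 1.8 and Theorem 1.9] Fix $n\ge2$ and $0<\varepsilon<1$. Among the nontrivial Galois extensions $K/\mathbb Q$ of degree at most $n$ there is a set of *bad* fields, with $O(Y^{2\varepsilon})$ members of discriminant $|d_K|\le Y$. If $K$ is not bad and $\chi$ is a faithful irreducible character of its Galois group, then
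$$\Big|\sum_{p\le z}\chi(\mathrm{Fr}_p)\Big|\le \frac z{\log z}\exp(-c\sqrt{\log z})\qquad\text{for } z\ge(\log|d_K|)^{2+[K:\mathbb Q]/2\varepsilon},$$
where $c=c(n,\varepsilon)>0$.

**Reduction.** Let $g$ be as in Theorem 1. A polynomial in the $T(p^2)$ projects $g$ to a nonzero eigenform orthogonal to the unary theta series. Expanding its coefficients in a basis of $\mathbb C$ over $\overline{\mathbb Q}$ gives an eigenform with algebraic coefficients and no larger support. Next apply $\mathsf U_{n_0}$, where $n_0$ is in the support. Finally take a combination of twists and rescale. We obtain a form $g'$ with $\mathcal N_{g'}(X)\ll\mathcal N_g(CX)$ for some $C$. So we may assume from now on that:

> $g$ is an eigenform as in (Q2), with algebraic coefficients and $a(1)=1$, and $a(n)=0$ unless $n$ is a unit square in $\mathbb Q_p$ for every $p\mid N$.

Put $y_s=\exp(e^s)$. We will prove the following.

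**Proposition 2.1.** *There are a constant $A_0$ and a set of positive integers $s$, of positive lower density, such that for these $s$*
$$\#\{n\le X\ \text{squarefree}: a(n)\neq0\}\gg_g X\,\frac{\log y_s}{\log X}\qquad\text{for all }X\ge y_s^{A_0}.$$

This implies Theorem 1. For each such $s$, the range $y_s^{A_0}\le u\le y_{s+1}^{A_0}$ contributes $\gg1$ to $\int\mathcal N_g(u)\,du/(u^2\log u)$. There are $\gg\log\log X$ such ranges below $X$, so partial summation gives the first assertion. Taking the largest admissible $s$ gives the last one.

## 3. Cells and traces modulo 2

Fix an embedding $\overline{\mathbb Q}\hookrightarrow\overline{\mathbb Q}_2$, with $v(2)=1$. Choose a finite extension of $\mathbb Q_2$ that contains all $a(n)$ and the square roots of the values of $\psi$, and over which $\rho_f$ is defined. Let $\mathcal O$ be its ring of integers and $\varpi$ a uniformizer. Fix a power $Q\ge2$ of 2 with $\varpi^{Q/2}\in2\mathcal O$. Put
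$$\alpha(p)=\min(1,v(b_p)).$$

Let $K_0$ be the field cut out by $\rho_f$ modulo 2 on a stable lattice. Put $\Delta=\mathrm{Gal}(K_0/\mathbb Q)$ and $d=|\Delta|$. Call $x\in G_{\mathbb Q}$ a *2-element* if its image in $\Delta$ has 2-power order. Since $\det\rho_f\equiv1\pmod 2$, this is equivalent to $\varpi\mid\operatorname{tr}\rho_f(x)$.

For squarefree $h$ prime to $N$, consider the maximal pro-2 extension of $K_0$ unramified outside $Nh\infty$. Let $\Gamma_h$ be its Galois group over $\mathbb Q$, and $H_h$ its Galois group over $K_0$. We drop $h$ when it is clear.

A *signed prime* is a pair $\mathbf p=(p,\epsilon_p)$ with $p\nmid N$ and $\epsilon_p=\pm1$. A *cell* $c$ is a finite set of signed primes with distinct $p$. Let $h=h(c)$ be the product of its primes, and put
$$G_c=\sum_n a(hn)q^n,\qquad \nu(c)=v(G_c),$$
where $n$ runs over the integers with $\big(\frac{hn/p}{p}\big)=\epsilon_p$ for all $p\mid h$. By (Q1), $G_c$ is a cusp form of character $\psi\chi_h$, with eigenvalues $\lambda_\ell$ for $\ell\nmid Nh$. It is supported on integers prime to $Nh$.

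Write $c+\mathbf p$ for $c$ with a new signed prime adjoined. The coefficients of $G_{c+\mathbf p}$ are the $G_c[pn]$ with $(\frac{hn}p)=\epsilon_p$. Hence $\nu(c+\mathbf p)\ge\nu(c)$. We call $\mathbf p$ *free for $c$* if equality holds.

**Test functions.** The function $\xi=\sqrt\psi \bmod 2$ is a well-defined character with values in $(\mathcal O/2)^\times$. Let $G$ be a cusp form of weight $k+\frac12$ with coefficients in $\mathcal O$. Suppose its level has the same prime factors as $Nh$, its character is $\psi$ times a real character, and its eigenvalues are $\lambda_\ell$ for $\ell\nmid Nh$. Define
$$\phi_G(n)=\xi(n)^{-1}G[n]\bmod 2\qquad (n\text{ prime to }Nh).$$
A *test function of level $h$* is the reduction of such a $\phi_G$ modulo a power of $\varpi$ dividing 2.

For $\ell\nmid Nh$ put $(T_\ell\phi)(n)=\phi(\ell n)+\phi(n/\ell)$. Let $A=A(\phi)$ be the quotient of the polynomial ring $\mathcal O[T_\ell:\ell\nmid Nh]$ by the annihilator of $\phi$. It has characteristic 2.

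**Lemma 3.1.** *The ring $A$ is finite. There is a continuous class function $t:G_{\mathbb Q}\to A$, unramified outside $Nh$, with*
$$t(\mathrm{Fr}_\ell)=T_\ell,\qquad t(x)t(y)=t(xy)+t(xy^{-1}),\qquad t(x)^2=\operatorname{tr}\rho_f(x).$$

*Proof.* The form $\theta G$ has weight $k+1$ and is congruent to $G$ modulo 2. Consider the Hecke algebra, away from the level, of its space of cusp forms. It is finite over $\mathcal O$ and embeds in a product of fields indexed by newforms $F$. By Chebotarev's theorem it contains $\operatorname{tr}(x)=(\operatorname{tr}\rho_F(x))_F$ for every $x$.

We have $\operatorname{tr}(x)\operatorname{tr}(y)=\operatorname{tr}(xy)+\det(y)\operatorname{tr}(xy^{-1})$ and $\det\equiv\xi^2\pmod 2$. The $\ell$th Hecke operator acts on $\phi_G$ as $\xi(\ell)T_\ell$. So $t=\xi^{-1}\operatorname{tr}$ has the first two properties. Finally, (Q1) gives
$$(T_\ell^2\phi)(n)=\phi(\ell^2n)+1_{\ell\nmid n}\,\phi(n)+\phi(n/\ell^2)=b_\ell\,\phi(n).\qquad\square$$

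Thus $t(x)\phi=T_\ell\phi$ whenever $\mathrm{Fr}_\ell$ is close enough to $x$, and identities for the $T_\ell$ pass to $t$.

Extend $t$ linearly to $A[G_{\mathbb Q}]$, and define the finite $A$-algebra
$$E=E(\phi)=A[G_{\mathbb Q}]\big/\{z:\ t(zy)=0\text{ for all }y\}.$$
Then $t$ descends to $E$, and for $x\in G_{\mathbb Q}$ we have in $E$
$$x+x^{-1}=t(x),\qquad x^2+1=t(x)\,x. \tag{3.1}$$
If $x$ is not a 2-element, then $t(x)$ is a unit. If $x$ is a 2-element, then $t(x)^Q=0$, and so $x^{2Q}=1$ in $E$. In particular $t$ factors through $\Gamma_h$.

We use three ideals of $A$:

- $\mathfrak t$, generated by all $t(x)$;
- $\mathfrak n$, generated by the $t(x)$ with $x$ a 2-element;
- $\mathfrak n_U$, generated by $t(U)$, for a subgroup $U\subset H$.

The ideal $\mathfrak n$ is nilpotent. An element $w\in A$ vanishes in $E$ exactly when $w\mathfrak t\phi=0$.

Suppose that $t(xU)=0$ in some quotient ring of $E$. By (3.1), every element of $xU$ then has square 1. So these elements invert $U$, the image of $U$ is abelian, and
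$$y+u^{-1}yu=y(1+u^2)=t(u)\,yu\qquad(y\in xU,\ u\in U). \tag{3.2}$$

**Lemma 3.2.** *Let $\phi'\in A\phi$, and let $p\nmid Nh$ be prime.*

1. *If $\phi'\ne0$, then $\phi'(1)\ne0$ or $\mathfrak t\phi'\ne0$.*
2. *If $\mathfrak t\phi'\ne0$, then $(t(x)\phi')(1)\ne0$ for some $x$. Also $\phi'(\ell)\ne0$ for infinitely many primes $\ell$ with either prescribed value of $(\frac\ell p)$.*

*Proof.* By the trace identity, $\mathfrak t$ is the $\mathcal O$-span of the $t(x)$, and $A=\mathcal O+\mathfrak t$. For each $n$ there is $T_n\in A$ with $\phi''(n)=(T_n\phi'')(1)$ for all $\phi''\in A\phi$. This gives (1) and the first part of (2). The rest is Chebotarev's theorem, since $t$ is unramified at $p$. $\square$

**Lemma 3.3.** *If $U\subset H$ is open and normal of index $i$ in $\Gamma$, then $\mathfrak n^{2Q(r+i)}\subset\mathfrak n_U^r$ for all $r\ge1$.*

*Proof.* Let $J_x$ be the ideal generated by $t(xU)$. The trace identity gives $J_x^2\subset J_{x^2}+\mathfrak n_U$. For a 2-element $x$ it follows that $J_x^{2Q}\subset\mathfrak n_U$. Among any $2Q(r+i)$ elements of $\Gamma$ there are $r$ disjoint groups of size $2Q$, each lying in one coset of $U$. $\square$

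When $G_c\ne0$, scale it to have valuation zero. Let $\phi_c$ be the resulting test function modulo 2, and $\bar\phi_c$ its reduction modulo $\varpi$. Put $E_c=E(\bar\phi_c)$. The *depth* of $c$ is the least $m\ge0$ with $\mathfrak n^mE_c=0$.

Lemma 3.2 has two consequences, for every prime $p\nmid Nh$.

**(F1)** The minimum $\nu(c)$ is attained at an index $n$ that is 1 or a prime, with $(\frac np)=1$.

**(F2)** If $t(\mathrm{Fr}_p)\ne0$ in $E(\phi)$, then $\phi(p\ell)\neq0$ for primes $\ell$ with either value of $(\frac \ell p)$. In particular, if $\mathbf p$ is not free for $c$, then $t(\mathrm{Fr}_p)=0$ in $E_c$.

## 4. Two bounds for $\nu$

The first argument is in the spirit of Bruinier [Br].

**Lemma 4.1.** *Every $G_c$ is nonzero. There is a constant $C_1$ such that always*
$$\nu(c+\mathbf p)-\nu(c)\le j(p):=C_1+2v(p^2-1).$$

*Proof.* By induction, suppose that $G=G_c$ is nonzero, of level $M$. The function $G(z/p^2)$ is invariant under $\Gamma_1(M)\cap\Gamma^0(p^2)$ for the theta multiplier. By the definition of $T(p^2)$, its trace to $\Gamma_1(M)$ is $p^2\lambda_pG$. Therefore
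$$F(z)=\frac1p\sum_{u\bmod p}G\Big(\frac{z+pu}{p^2}\Big)=\sum_nG[pn]\,q^{n/p}$$
is invariant under $\Gamma_1(M)\cap\Gamma^0(p)$. Its translates $F_x$ under $\Gamma_1(M)$ are indexed by $x\in\mathbb P^1(\mathbb F_p)$, with $F_x(z)=F(z+x)$ for $x\in\mathbb F_p$. They satisfy
$$\sum_{x\in\mathbb P^1(\mathbb F_p)}F_x=p\lambda_pG,\qquad\sum_{x\in\mathbb F_p}F_x=p\,\mathsf U_{p^2}G .$$

The vectors of sum zero in $\mathbb C[\mathbb P^1(\mathbb F_p)]$ form an irreducible representation of $\mathrm{SL}_2(\mathbb F_p)$ of dimension $p$. It contains
$$w=\sum_{x\in\mathbb F_p}e^{-2\pi irx/p}[x]\quad(p\nmid r),\qquad w'=p[\infty]-\sum_{x\in\mathbb F_p}[x].$$
Schur's lemma gives $\sum_\gamma\langle w',\gamma w\rangle\,\gamma w=p(p^2-1)\,w'$, and the coefficients on the left are algebraic integers.

Apply the map $[x]\mapsto F_x$. The image of $w$ is $p\sum_{n\equiv r\ (p)}G[pn]q^{n/p}$. It has valuation at least $\nu(c+\mathbf p)$ if we choose $(\frac{hr}p)=\epsilon_p$. By (Q4), so do its translates.

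The image of $w'$ is $p^2\lambda_pG-p(p+1)\mathsf U_{p^2}G$. By (Q1), its coefficient at an index $n$ prime to $p$ is a unit times $\kappa_p^{\pm}G[n]$, where $\pm1=(\frac{hn}p)$ and $\kappa_p^\pm=b_p\mp(p^k+p^{k-1})$. Hence
$$\nu(c+\mathbf p)\le v(p^2-1)+v(\kappa_p^{\pm})+v(G[n]). \tag{4.1}$$
Deligne's bound gives $\kappa^\pm_p\ne0$. So $G_{c+\mathbf p}\ne0$, by (F1).

Since $\kappa_p^--\kappa_p^+=2p^{k-1}(p+1)$, one of the two signs has $v(\kappa_p^\pm)\le v(p^2-1)$. It remains to find $n$ with this sign and with $v(G[n])\le\nu(c)+C_1$.

Fix a prime $\ell_0\nmid N$, and put $C_1=v(\ell_0^2-1)+\max_\pm v(\kappa^\pm_{\ell_0})$. These valuations are unchanged if $\ell_0$ is replaced by a prime $\ell$ with the same Frobenius in a suitable fixed field unramified outside $N$. Choose such an $\ell\nmid hp$ for which $(\frac{h\ell}p)$ is the desired sign. By (4.1) and (F1), $\nu(c+(\ell,1))\le\nu(c)+C_1$. By (F1) again, this minimum is attained at some $n'$ with $(\frac{n'}p)=1$. Take $n=\ell n'$. $\square$

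The second bound uses Zhao's induction [Zh].

**Lemma 4.2.** *The quantity $\Xi(c)=\nu(c)-\frac12\sum_{p\mid h}\alpha(p)$ is bounded below.*

*Proof.* Choose a $\overline{\mathbb Q}$-linear map $\Pi:\mathbb C\to\overline{\mathbb Q}$ with $\Pi(L(f,k))=1$. For squarefree $r$ prime to $N$, put $\mathcal L_r=\Pi\big(L(f\otimes(\frac\cdot r),k)\big)$.

By Manin's continued fraction argument, the periods $\int_x^{i\infty}f(z)P(z)\,dz$ with $x\in\mathbb Q$, $P\in\mathbb Z[z]$ and $\deg P\le2k-2$ lie in a finitely generated group. Let $n$ be odd, and let $\varphi:\mathbb Z/n\to\mathbb Z$ be any function. Fourier inversion and the Mellin transform express the value of $\sum\varphi(m)b_mm^{-s}$ at $s=k$ as a fixed constant times a combination of these periods, with coefficients in $\mathbb Z[1/n,e^{2\pi i/n}]$. So $\Pi$ of this value has valuation at least $-C_0$, with $C_0$ independent of $n$ and $\varphi$.

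Take $n$ squarefree and prime to $N$, and $\varphi(m)=\prod_{p\mid n}\frac12\big((\frac mp)+(\frac mp)^2\big)$. We get
$$v\Big(\sum_{r\mid n}\mathcal L_r\prod_{p\mid n/r}\big(1-(\tfrac pr)b_pp^{-k}+p^{-1}\big)\Big)\ge\omega(n)-C_0,$$
where $\omega(n)$ is the number of prime factors. Each Euler factor has valuation at least $\alpha(p)$. By induction, $v(\mathcal L_n)\ge\sum_{p\mid n}\alpha(p)-C_0$.

For squarefree $n$ in the support of $g$, (Q2) gives $2v(a(n))=v(\mathcal L_n)$. Now use (F1). $\square$

## 5. Zeros of the trace are dihedral

Let vol be the Haar probability measure on $\Gamma=\Gamma_h$. For an open normal subgroup $U\subset H$ of $\Gamma$, let $U^\flat$ be the closed subgroup generated by the commutators and $2Q$th powers in $U$. It is open, because $H$ is finitely generated.

A conjugation-invariant measure $\mu$ on $\Gamma$ is *$D$-uniform* if
$$\tfrac12\operatorname{vol}(Y)\le\mu(Y)\le2\operatorname{vol}(Y)$$
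for every such $U$ of index at most $D$ and every coset $Y$ of $U^\flat$. This is all the equidistribution that we shall have for primes.

Call $x\in\Gamma$ *$C$-dihedral for $\phi$* if $\mathfrak n^C\,t(xU)=0$ in $E(\phi)$ for some open normal $U\subset H$ of index at most $C$ in $\Gamma$.

**Proposition 5.1.** *For each $\beta>0$ there are $C,D\ge d$ with the following property. For every $h$, every test function $\phi$ of level $h$, and every $D$-uniform $\mu$,*
$$\mu\{x:\ t(x)=0\text{ in }E(\phi),\ x\text{ is not $C$-dihedral}\}<\beta.$$

*Proof.* We may assume $E\ne0$. Let $Z'$ be a conjugation-invariant set with $\mu(Z')\ge\beta$, on which $t=0$ in $E$. It suffices to find a $C$-dihedral element in $Z'$.

Below, "bounded" means bounded in terms of $\beta$, $d$ and $Q$. We use uniformity a bounded number of times, for subgroups of bounded index, and this determines $D$. Every subgroup of bounded index contains one that lies in $H$, is normal in $\Gamma$, and still has bounded index.

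Let $S$ be the preimage in $\Gamma$ of a Sylow 2-subgroup of $\Delta$. All elements of $Z'$ are 2-elements, so $Z=Z'\cap S$ has $\mu(Z)\ge\beta/d$. Let $R\subset E$ be the $A$-span of $S$. Then $t(R)\subset\mathfrak n$. For an ideal $\mathfrak a\subset A$, let $S_{\mathfrak a}$ be the image of $S$ in $(R/\mathfrak aR)^\times$.

*Claim. If $S_{\mathfrak a}$ is $B$-almost abelian with $B$ bounded, then:*

- *(i) each fibre of $S\to S_{\mathfrak a}$ has $\mu$-measure at most $2B/|S_{\mathfrak a}|$;*
- *(ii) $S_{\mathfrak{na}}$ is $B'$-almost abelian with $B'$ bounded.*

Let $K\le U_1\le S_{\mathfrak a}$ be as in (Q5). Choose $U\subset H$, normal of bounded index in $\Gamma$, that maps into $U_1$. Then $U^\flat$ maps into $K$, and (i) follows from uniformity.

By (i), the image of $Z$ fills a proportion at least $\beta/(2dB)$ of $S_{\mathfrak a}$. Suppose $y\in S$ has the same image as some $x\in Z$. Then $y-x\in\mathfrak aR$, so $t(y)-t(x)\in\mathfrak{na}$. By (3.1), $y^2=1$ in $S_{\mathfrak{na}}$. Now (Q5) gives (ii).

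*Step 1: choosing a coset.* Put $l=6Q+1$. Start from $\mathfrak a=A$ and apply (ii) $l$ times. Thus $S_{\mathfrak n^l}$ is $B$-almost abelian with $B$ bounded. Let $K\le U_1$ be the corresponding subgroups.

Choose $x\in Z$ whose coset of $U_1$ carries at least $1/B$ of the mass of $Z$. The elements of this coset with square in $K$ form the set $xU_2$, where $U_2$ is the subgroup $\{u\in U_1:x^{-1}uxu\in K\}$. By (i), $U_2$ has bounded index. Choose $U\subset H$, normal of bounded index in $\Gamma$, that maps into $U_2$. Let $J\subset A$ be the ideal generated by $t(xU)$.

For $y\in xU$, the element $t(y)y=y^2+1$ takes at most $B$ values modulo $\mathfrak n^lR$. Choose one $y$ for each value, and let $\mathfrak b$ be the ideal generated by their traces. Then
$$JR\subset(\mathfrak n^l+\mathfrak b)R,\qquad\mathfrak b^{QB}=0. \tag{5.1}$$

*Step 2: commutators.* The image of $U$ in $S_J$ is abelian. Applying (ii) $l$ more times shows that $S_{\mathfrak n^lJ}$ is almost abelian with bounded constant. Passing to the centralizer of its small normal subgroup, we find $U'\subset U$, normal of bounded index $i$ in $\Gamma$, whose image in $S_{\mathfrak n^lJ}$ is nilpotent of class at most 2.

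Write $[n,u]=n^{-1}u^{-1}nu$. Let $j\in J$, $y\in xU$ and $u\in U$. The calculation (3.2), made in $R/JR$, gives
$$[1+jy,u]\equiv1+j\,t(u)\,yu\pmod{J^2R}.$$
Start with $y^2=1+t(y)y$ and take $u_1,u_2,u_3\in U'$. Then
$$[[[y^2,u_1],u_2],u_3]\equiv1+t(y)t(u_1)t(u_2)t(u_3)\,yu_1u_2u_3\pmod{J^2R}.$$
The left side is trivial in $S_{\mathfrak n^lJ}$, because $[y^2,u_1]\in U'$. Together with (5.1), this gives
$$\mathfrak n_{U'}^3\,JR\subset(\mathfrak n^lJ+J^2)R\subset(\mathfrak n^l+\mathfrak b)\,JR.$$

*Step 3: conclusion.* Iterate this inclusion $r$ times and use Lemma 3.3:
$$\mathfrak n^{2Q(3r+i)}JR\subset(\mathfrak n^l+\mathfrak b)^rJR\subset\mathfrak n^{l(r-QB)}JR .$$
For $r=lQB+2Qi+1$ the last exponent exceeds the first. Since $\mathfrak n$ is nilpotent, $\mathfrak n^{2Q(3r+i)}JR=0$. So $x$ is $C$-dihedral with $C$ bounded. $\square$

## 6. The cost of a pair of primes

Given $\beta$, take $C,D$ from Proposition 5.1, and put $m_0=C+2Q(C^2+2)$.

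**Proposition 6.1.** *Let $c$ have depth greater than $m_0$, and let $\mathbf p$ not be free for $c$. Suppose that $G_c[p]=0$ and that $\mathrm{Fr}_p$ is $C$-dihedral for $\bar\phi_c$. Then there is a conjugation-invariant open set $Z\subset\Gamma_{hp}$, with $\mu(Z)<\beta$ for every $D$-uniform $\mu$, such that*
$$\nu(c+\mathbf p+\mathbf p')\le\nu(c)+\alpha(p)\qquad\text{whenever }\mathrm{Fr}_{p'}\notin Z.$$

*Proof.* Let $G$ be $G_c$ scaled to have valuation zero, and let $M$ be its level. Write $\phi=\phi_c$, $\bar\phi=\bar\phi_c$ and $\chi=(\frac\cdot p)$. At one place above $p$, choose a Frobenius element $x\in G_{\mathbb Q}$ and an inertia element $\sigma$ with $\chi(\sigma)=-1$. By (F2), $t(x)=0$ in $E_c$.

Let $1_\pm$ be the indicator function of $\chi(n)=\pm1$. The definition of $T_\ell$ shows that, on integers prime to $p$,
$$t(y)(1_\pm\phi')=1_{\pm\chi(y)}\,t(y)\phi' \tag{6.1}$$
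for every $\phi'$ in the Hecke module of a test function.

*Step 1.* We construct a test function $W$ of level $hp$, and an element $\tau$ equal to 1 in $E_c$, such that
$$\big(t(y\tau)+t(y)\big)W=\pi\,t(yx)\bar\phi\qquad\text{for all }y \tag{6.2}$$
on integers prime to $p$. Here $\pi$ generates the minimal nonzero ideal of the ring in which $W$ takes values.

*Case $\alpha(p)<1$.* Let $W$ be the test function of $\mathsf U_pG$ modulo $\varpi b_p$. It is the restriction of $\xi(p)t(x)\phi$. Take $\tau=x^2$. Then (6.2) follows from $t(yx^2)+t(y)=t(yx)t(x)$ and $t(x)^2=b_p$.

*Case $\alpha(p)=1$.* The function $T_p\bar\phi$ is killed by $\mathfrak t$, and it vanishes at 1 because $G[p]=0$. So it is zero, by Lemma 3.2. Put $\zeta=\psi_0(p)\chi_h(p)p^{k-1}$, a unit congruent to $\psi(p)$ modulo 2. It follows that
$$G'=\varpi^{-1}(\mathsf U_p+\zeta\mathsf V_p)G$$
has integral coefficients. Take $W=\phi_{G'}$ and $\tau=\sigma$.

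We use the inertia identity of [BT, §5]. The form $\theta G'$ has level $Mp$, and the $p$-part of its character is $\chi$. Apply (Q3) to a newform $F$ occurring in this space. In a suitable basis $\rho_F(\sigma)=\mathrm{diag}(1,-1)$ and $\rho_F(x)=\mathrm{diag}(F[p],*)$. Also $\mathsf U_p$ acts by $F[p]$ on all oldforms arising from $F$. Comparing the lower right matrix entries gives, on the whole space,
$$\det(x)\big(\operatorname{tr}(y\sigma)-\operatorname{tr}(y)\big)=\big(\operatorname{tr}(y\sigma x)-\operatorname{tr}(yx)\big)\mathsf U_p .$$

Apply this to $\theta G'$ and reduce modulo 2. By (Q1), for $p\nmid n$,
$$G'[pn]=\varpi^{-1}\big(\lambda_p+2\zeta\,1_-(n)\big)G[n].$$
The operators $t(y\sigma x)$ and $t(yx)$ agree on $\phi$, so the term with $\lambda_p/\varpi\in\mathcal O$ cancels. By (6.1), the other term gives a unit times $(2/\varpi)\,t(yx)\phi$. This proves (6.2).

*Step 2.* In both cases let $W'$ be $W$ multiplied by the indicator of $(\frac{hn}p)=\epsilon_p$. This is a test function attached to a scalar multiple of $G_{c+\mathbf p}$. By construction,
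$$W'(n)\ne0\quad\Longrightarrow\quad v(G_{c+\mathbf p}[n])\le\nu(c)+\alpha(p).$$
Put $Z=\{y:t(y)=0\text{ in }E(W')\}$. By (F2), the required inequality holds when $\mathrm{Fr}_{p'}\notin Z$. By Proposition 5.1, it now suffices to show that no element is $C$-dihedral for $W'$.

*Step 3.* Suppose some element is. Intersect the subgroups witnessing the two dihedral conditions. This gives a normal subgroup $U$ of index at most $C^2$ in $\Gamma_{hp}$.

For each $z$ in the normal subgroup generated by $\tau$ there is $\partial z\in E_c$ with
$$\big(t(yz)+t(y)\big)W=\pi\,t(y\,\partial z)\bar\phi\qquad\text{for all }y.$$
Indeed, by (6.2), and because $\tau=1$ in $E_c$, we can take
$$\partial\tau=x,\quad \partial(zz')=\partial z+\partial z',\quad \partial(z^{-1})=\partial z,\quad \partial(u^{-1}zu)=u^{-1}(\partial z)u.$$

Take $z=[[\tau,u_1],u_2]$ with $u_1,u_2\in U$. Then $z\in[U,U]$. Let $w$ be any product of $C$ traces of 2-elements. The image of $U$ in $E(W')$ is abelian modulo the annihilator of $w$. Hence $w\big(t(yz)+t(y)\big)W'=0$ for all $y$.

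Since $\chi(z)=1$, (6.1) shows that $w\,t(y\,\partial z)\bar\phi$ vanishes on one of the two classes $\chi(n)=\pm1$. Replacing $y$ by $y\sigma$ switches the class and leaves this function unchanged. So it vanishes on all integers prime to $p$, and hence identically, by Lemma 3.2. Thus $w\,\partial z=0$ in $E_c$.

On the other hand, (3.2) applied twice, modulo the annihilator of $w$ in $E_c$, gives
$$w\,\partial z=w\,t(u_1)t(u_2)\,xu_1u_2 .$$
Therefore $\mathfrak n^C\mathfrak n_U^2E_c=0$. By Lemma 3.3 the depth of $c$ is at most $m_0$, a contradiction. $\square$

## 7. Nonzero coefficients

Let $H^2$ be the closed subgroup generated by the squares in $H$. It contains $H^\flat$.

**Lemma 7.1.** *Let $c$ have depth $m\ge1$.*

1. *If $m\ge2$ and $\mu$ is $d$-uniform, the 2-elements $x$ with $t(x)\ne0$ in $E_c$ have $\mu$-measure at least $1/(8d)$.*
2. *For 2-elements $x_1,\dots,x_{m-1}$ and arbitrary $x_m\in\Gamma$, put*
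$$\Phi(x_1,\dots,x_m)=\big(t(x_1)\cdots t(x_m)\bar\phi_c\big)(1).$$
*Then $\Phi$ is a class function on $\Gamma/H^2$ in each variable. Its support has volume $\gg_{g,m}2^{-\omega(h)}$.*

*Proof.* We have $t(xu^2)+t(x)=t(xu)t(u)$ and $\mathfrak n^mE_c=0$. So the product $t(x_1)\cdots t(x_{m-1})\in E_c$ depends only on the $x_i$ modulo $H^2$, and so does $\Phi$.

An automorphism that inverts more than $3/4$ of a finite group inverts all of it. Apply this classical fact modulo the annihilator of some $w\in A$, and use (3.1). It shows that if $w\,t(x)\ne0$ in $E_c$, then $w\,t(xu)\ne0$ for at least a quarter of all $u\in H$.

Start from a nonzero product $t(x_1)\cdots t(x_{m-1})$. Varying $x_1$ within its coset of $H$ proves (1). Varying all the $x_i$ in turn shows that the product is nonzero on a set of tuples of volume at least $(4d)^{1-m}$.

Fix such a tuple, with product $w$. Let $E'$ be $E_c$ modulo the annihilator of $w$. Then $\mathfrak nE'=0$. By Lemma 3.2, $\Phi$ is a nonzero function of $x_m$, and it extends linearly to $E'$. The group $H$ maps to $E'$ through $V=H/H^2$, so it spans a commutative subalgebra $\mathcal H$.

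For $u\in\Gamma$ and $y\in H$, (3.1) gives in $E'$
$$z:=uy+yu=t(u)y+t(uy^{-1}).$$
If $u$ is a 2-element, then $z=0$. Otherwise $t(u)$ is a unit, and $uz+zu=t(u)z$, that is, $zu=u^{-1}z$. Both $z$ and $u^{-1}z=y+u^{-1}yu$ lie in $\mathcal H$.

Let $z'$ be formed from the same $u$ and another $y'\in H$. Then $u^{-1}zz'=z'u^{-1}z=uzz'$. Thus $t(u)zz'=0$, so $zz'=0$. Since $[u,y]+1=u^{-1}zy$, we obtain in every case
$$([u,y]+1)([u,y']+1)=0.$$

The subspace $V_1=[V,\Gamma]$ is generated by the $[u,y]$, with $u$ among $d$ coset representatives of $H$. Hence the $(d+1)$st power of its augmentation ideal vanishes in $E'$. So, on each coset of $V_1$, the function $\Phi$ of $x_m$ is a polynomial of degree at most $d$. A nonzero polynomial function of degree at most $d$ on an $\mathbb F_2$-vector space is nonzero on a proportion at least $2^{-d}$ of it.

Finally, inflation and restriction give
$$|V/V_1|=|H^1(H,\mathbb F_2)^\Gamma|\le|H^1(\Gamma,\mathbb F_2)|\cdot|H^2(\Delta,\mathbb F_2)|\ll2^{\omega(h)}.$$
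This proves (2). $\square$

## 8. Random cells

Include each prime $p\nmid N$ independently with probability $1/(p+1)$, and give it a uniformly random sign. Let $\mathbf c_s$ be the cell formed by the included primes $p\le y_s$. For a cell $c$ supported on such primes,
$$\Pr(\mathbf c_s=c)=\frac1{2^{\omega(h)}h}\prod_{p\le y_s,\ p\nmid N}\Big(1+\frac1p\Big)^{-1}\asymp\frac1{2^{\omega(h)}\,h\log y_s}. \tag{8.1}$$
Call $I_i=(y_i,y_{i+1}]$ a *window*. By Mertens' theorem, $\sum_{p\in I_i}1/p\to1$.

Fix integers $L\ge1$ and $D\ge d$. Call a cell *regular* at scale $s$ if the following holds. For every open normal $U\subset H_h$ of index at most $D$ in $\Gamma_h$, every conjugacy class $Y$ of $\Gamma_h/U^\flat$, and every $z\ge y_{s-L}$,
$$0.9\le\frac{\#\{p\le z:\ p\nmid Nh,\ \mathrm{Fr}_p\in Y\}}{\operatorname{vol}(Y)\,\pi(z)}\le1.1 .$$

Let $\mu_i$ be the invariant measure that gives mass $1/p$ to the class of $\mathrm{Fr}_p$, for each $p\in I_i$ not dividing $h$. If $s$ is large and the cell is regular, partial summation shows that $\mu_i$ is $D$-uniform for all $i\ge s-L$.

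**Lemma 8.1.** *The probability that $\mathbf c_s$ is regular tends to 1.*

*Proof.* With probability tending to 1 we have $\omega(h)\le2s$, and so $\log h\le2se^s$. By Kummer theory, $H_h$ then has $O(s)$ generators. By Schreier's bound, so does $U$. Hence $|\Gamma_h/U^\flat|\le e^{O(s)}$.

Every irreducible character $\chi$ of this group occurs in the induction of a character of the abelian group $U/U^\flat$. So $\chi$ cuts out a field $K$ of degree at most $n=D(2Q)^D$. Let $r(K)$ be the product of the primes that ramify in $K$ and do not divide $N$. Then $r(K)\mid h$ and $|d_K|\ll r(K)^n$.

Apply (Q6) with $\varepsilon=1/(4n)$. There are $O(R^{1/2})$ bad fields with $r(K)\le R$. Since $\Pr(r\mid h)\le1/r$, the probability that some bad $K$ has $r(K)\mid h$ and $r(K)>R$ is $O(R^{-1/2})$.

Outside this event, use (Q6) for the fields that are not bad. For the finitely many bad fields with $r(K)\le R$, use Chebotarev's theorem with its classical error term. For large $s$, every nontrivial $\chi$ then satisfies
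$$\sum_{p\le z,\ p\nmid Nh}\chi(\mathrm{Fr}_p)\ll z\exp(-(\log z)^{1/3})\qquad(z\ge y_{s-L}).$$
Since $e^{O(s)}\le(\log z)^{O(1)}$, orthogonality of characters gives regularity. Finally, $R$ was arbitrary. $\square$

**Proposition 8.2.** *There are $m_0$ and $\delta>0$ such that*
$$\Pr(\mathbf c_s\text{ has depth}\le m_0)\ge\delta \tag{8.2}$$
*for a set of integers $s$ of positive lower density.*

*Proof.* We will choose $L$ large, and then $\beta$ and $\delta$ small. Let $C,D,m_0$ be attached to $\beta$ as in §6, and let $s$ be large in terms of all these. Consider the block of primes in $(y_{s-L},y_s]$.

Let $J$ and $J^*$ be the sum and the maximum of $j(p)$ over the included primes of the block. We have $\sum_{p\in I_i}j(p)^2/p\ll1$. This follows from the Brun–Titchmarsh inequality for the moduli $2^a\le\sqrt{y_i}$, and from the trivial bound for larger moduli. Hence
$$\mathbb E J^2\ll L^2,\qquad \mathbb EJ^*\ll\sqrt L,$$
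with constants depending only on $g$. By Lemma 4.1, the increment $\Theta=\Xi(\mathbf c_s)-\Xi(\mathbf c_{s-L})$ is at most $J$. So $\mathbb E\Theta\le C_2L$ for some $C_2$.

We claim that $\mathbb E\Theta\le-1$ whenever (8.2) fails. The proposition follows by summing over the multiples $s$ of $L$. Indeed, $\Xi$ is bounded below by Lemma 4.2, so (8.2) must hold for a proportion at least $1/(1+C_2L)+o(1)$ of them.

*An exceptional event.* Suppose that (8.2) fails. Call a cell $c$ *intermediate* if $\mathbf c_{s-L}\subset c\subset\mathbf c_s$. For each fixed $c$,
$$\Pr(c\text{ is intermediate})\le2e^L\Pr(\mathbf c_s=c). \tag{8.3}$$
Given that $c$ is intermediate, the other primes of the block are still included independently. Let $\mathcal B$ be the event that at least one of the following occurs.

- (a) Some intermediate cell is irregular or has depth at most $m_0$.
- (b) There are an intermediate $c$ and distinct $\mathbf p,\mathbf p'\in\mathbf c_s\setminus c$, with $\mathbf p$ not free for $c$, such that $\nu(c+\mathbf p+\mathbf p')>\nu(c)+\alpha(p)$.

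By (8.3) and Lemma 8.1, (a) has probability at most $2e^L(\delta+o(1))$. If (b) occurs and (a) does not, then $c$ and $c+\mathbf p$ are regular. By (F2) and Proposition 6.1, one of three things then happens. We bound each using (8.3).

- $G_c[p]\ne0$. Then $h$ and $p$ determine all the signs of $c$. The probability is at most $4Le^L\,\mathbb E\,2^{-|\mathbf c_s|}=o(1)$.
- $\mathrm{Fr}_p$ lies in the exceptional set of Proposition 5.1 for $\bar\phi_c$. The probability is at most $2e^LL\beta$.
- $\mathrm{Fr}_{p'}$ lies in the set $Z$ of Proposition 6.1. The probability is at most $4e^LL^2\beta$.

So, for fixed $L$, we can make $\Pr(\mathcal B)$ as small as we like by choosing $\beta$ and $\delta$.

*Pairing the primes.* Go through the included primes of the block in increasing order. Keep a current cell, initially $\mathbf c_{s-L}$, and at most one waiting prime.

- If the next prime is free for the current cell, adjoin it.
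- If it is not free and no prime is waiting, let it wait.
- If it is not free and a prime is waiting, adjoin both.

At the end, adjoin the waiting prime if there is one.

Adjoining free primes to $c$ leaves $\nu(c)$ unchanged and cannot decrease $\nu(c+\mathbf p)$. So a waiting prime remains non-free. Outside $\mathcal B$, adjoining a pair therefore raises $\nu$ by at most
$$\min(\alpha(p),\alpha(p'))\le\tfrac12\big(\alpha(p)+\alpha(p')\big),$$
and so does not raise $\Xi$. Adjoining a free prime lowers $\Xi$ by $\alpha(p)/2$. The last waiting prime raises it by at most $J^*$.

Let $\mathcal G\le L$ count the windows of the block that contain exactly one included prime, where that prime is free for the current cell and has $\alpha(p)>0$. Then
$$\Theta\le J^*-\tfrac12v(\varpi)\,\mathcal G+(J+L)\,1_{\mathcal B}.$$

The current cell at the start of a window is intermediate, and it depends only on earlier primes. Suppose it is regular and has depth greater than $m_0$. By Lemma 7.1(1) and (F2), the window then contributes to $\mathcal G$ with conditional probability at least
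$$\frac1{8d}\prod_{p\in I_i}\Big(1+\frac1p\Big)^{-1}\ge\frac1{24d}.$$
Hence $\mathbb E\mathcal G\ge L(1-\Pr\mathcal B)/(24d)$. By Cauchy–Schwarz,
$$\mathbb E\Theta\le O(\sqrt L)-\frac{v(\varpi)}{48d}L+O\big(L\sqrt{\Pr\mathcal B}\big).$$
This is at most $-1$ if $L$ is large and $\beta,\delta$ are then chosen small. $\square$

**Proof of Proposition 2.1.** Let $s$ be large and satisfy (8.2), and write $y=y_s$. A cell of depth zero has $G_c[1]\ne0$, by Lemma 3.2. Its signs are then determined by $h$, so this has probability $o(1)$. Also $\mathbb E\log h\ll\log y$. Hence, for a suitable constant $A_1$, with probability at least $\delta/2$ the cell $\mathbf c_s$ is regular, has $h\le y^{A_1}$, and has depth between 1 and $m_0$.

Fix such a cell $c$, of depth $m$. Let $X\ge y^{A_0}$, where $A_0=A_1+3m_0$. Choose primes
$$\ell_1,\dots,\ell_{m-1}\in I_s,\qquad y_{s+1}<\ell_m\le X/(h\ell_1\cdots\ell_{m-1}),$$
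whose Frobenius elements lie in the support of $\Phi$. By regularity and Lemma 7.1(2), the number of choices is
$$\gg\frac{X}{2^{\omega(h)}\,h\log X}.$$

These primes are distinct, because $T_\ell^2=b_\ell\equiv0\pmod\varpi$ when $\mathrm{Fr}_\ell$ is a 2-element. So the value of $\Phi$ is $\bar\phi_c(\ell_1\cdots\ell_m)$. Thus $n=h\ell_1\cdots\ell_m\le X$ is squarefree and $a(n)\ne0$.

The integer $n$ determines $h$, as its $y$-smooth part. It also determines the signs $\epsilon_p=\big(\frac{n/p}p\big)$. So each $n$ arises from only one cell, and in at most $m_0!$ ways. Summing over $c$ and using (8.1) gives $\gg X\log y/\log X$ values of $n$. $\square$

This completes the proof of Theorem 1.

## 9. The corollaries

**Corollary 2.** Combinations of unary theta series are lacunary, and every form of weight $\frac12$ is one [SS]. Theorem 1 covers the cusp forms of weight $w\ge\frac32$. It remains to treat a form $g$ of weight $w\ge\frac32$ that is not cuspidal.

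For some rational $x$ we have $|g(x+iy)|\gg y^{-w}$ as $y\to0$. The function $y^w|g|^2$ is bounded by a multiple of the real-analytic Eisenstein series $E(z,w)$ of level one, whose constant term is $O(y^{1-w})$ as $y\to0$. By Parseval's identity, $\sum|a(n)|^2e^{-2\pi ny}\ll y^{1-2w}$. Cauchy–Schwarz now gives $\sum_{a(n)\ne0}e^{-2\pi ny}\gg1/y$. So $g$ is not lacunary.

**Corollary 3.** For odd $r\ge5$, the form $\eta(24z)^r$ is a nonzero cusp form of weight $r/2\ge\frac52$ on $\Gamma_0(576)$, with character. So Theorem 1 applies. The other cases are due to Euler, Jacobi and Serre [Se85].

**Corollary 4.** By (Q2) and the reduction in §2, some quadratic twist $f'$ of $f$ corresponds to a normalized form $g$. By Proposition 2.1, the squarefree $n$ with $a(n)\ne0$ have positive upper density. For each of them, (Q2) gives $L(f'\otimes\chi_n,k)\ne0$.
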